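\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}

\begin{document}

\title{Twist maps of the annulus: ergodic regions of instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a real-analytic area preserving twist map of the closed annulus that is Bernoulli with respect to area. Such maps fill a hypersurface in the space of $C^2$ twist maps, so that they occur in an open set of one-parameter families. The proof uses the fact that every area preserving tilt map becomes a twist map after a change of generators in the universal covering space.
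\end{abstract}

\maketitle

\section{Introduction}

The following notation is used throughout:
\begin{itemize}
\item $\T=\R/\Z$, and $\A=\T\times[0,1]$ is the closed annulus, with coordinates $(x,y)$;
\item $C_0=\T\times\{0\}$ and $C_1=\T\times\{1\}$;
\item $\tilde\A=\R\times[0,1]$, and $T$ is the translation by $(1,0)$;
\item $\D^r$ is the group of $C^r$ diffeomorphisms of $\A$ that preserve $dx\wedge dy$ and each boundary circle, with the $C^r$ topology.
\end{itemize}

\begin{definition*}
A map $f\in\D^r$ is a \emph{positive twist map} if the first coordinate of its lifts has a positive derivative with respect to $y$ everywhere. The annulus is a \emph{region of instability} of $f$ if $C_0$ and $C_1$ are the only invariant graphs.
\end{definition*}

Birkhoff \cite{Bi} showed that a region of instability contains orbits that travel from any neighborhood of $C_0$ to any neighborhood of $C_1$. There are even orbits asymptotic to $C_0$ in the past and to $C_1$ in the future \cite{Ma,L1}, and the topological entropy is positive \cite{An}. Le Calvez \cite{L2} has given a unified treatment of the theorems of Birkhoff and Mather, based on angles between foliations; see \cite{PaP} for recent results without the twist condition.

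All these statements concern sets of orbits that may have zero area. The picture drawn from numerical experiments \cite{Ch}, a stochastic layer bounded by two invariant curves, concerns the typical orbit, and elliptic islands usually spoil it. Our first result says that this picture can be exactly true.

\begin{theorem}\label{th:analytic}
There exists a real-analytic area preserving positive twist map of $\A$ that is Bernoulli with respect to area. Its Lyapunov exponents are almost everywhere non zero, and all its periodic orbits but one are hyperbolic.
\end{theorem}

In particular the annulus is a region of instability, the map is mixing, and almost every orbit is equidistributed. One could expect such maps to be extremely degenerate. In fact a single scalar condition is enough.

\begin{theorem}\label{th:codim}
There exist a map $f_0\in\D^\infty$, a neighborhood $\mathcal U$ of $f_0$ in $\D^2$ made of positive twist maps, a continuous function $\nu:\mathcal U\to\R$ that vanishes at $f_0$, and a flow $(h_s)_{s\in\R}$ in $\D^\infty$, such that for every $f\in\mathcal U$:
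\begin{enumerate}
\item $\nu(h_s\circ f)=\nu(f)+s$ if $s$ is small;
\item if $\nu(f)=0$, then $f$ is Bernoulli, its Lyapunov exponents are almost everywhere non zero, and all its periodic orbits but one are hyperbolic;
\item if $\nu(f)<0$, then $f$ has an elliptic periodic orbit.
\end{enumerate}
\end{theorem}

Thus every path in $\mathcal U$ along which $\nu$ changes sign contains a Bernoulli map, and these paths form a non empty open set. The ergodic map appears when an elliptic and a hyperbolic periodic orbit merge.

The twist condition is obtained from a general statement. A \emph{radial field} on a compact annulus is a continuous vector field without zeros that points strictly inwards on one boundary circle and strictly outwards on the other.

\begin{definition*}
A diffeomorphism $g$ \emph{tilts} a radial field $V$ if the angle from $V(g(z))$ to $Dg(z)V(z)$ has a continuous real determination that is positive everywhere and less than $\pi$ on the boundary.
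\end{definition*}

For the vertical field this is, up to the sign convention, the usual notion of a tilt map (see \cite{L2}). The angle may exceed $\pi$ in the interior, and we assume nothing about the integral curves of $V$.

\begin{theorem}\label{th:tilt}
Suppose that $g\in\D^\infty$ tilts a radial field, and let $\tilde g$ be a lift of $g$. If $N$ is large enough, the quotient of $\tilde\A$ by $T^N\circ\tilde g^{-1}$ is a compact annulus, and the map induced on it by $T$ is smoothly conjugate to an area preserving positive twist map of $\A$.
\end{theorem}

To our knowledge, no twist map of $\A$ of class $C^2$ was known to be ergodic. The classical examples of stochastic twist maps have singularities, like the stadium billiard \cite{Bu} and the piecewise linear maps of Wojtkowski \cite{W1}. Transitivity is generic for conservative diffeomorphisms of closed surfaces in the $C^1$ topology \cite{BoC}, but KAM theory prevents this in high regularity, and elliptic islands are abundant in the standard family \cite{Du}. Berger and Turaev \cite{BeT} create positive metric entropy by $C^\infty$-small perturbations near an elliptic point. Their stochastic sets lie in small disks and do not fill a region of instability.

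Without the twist condition, Katok \cite{Ka1} constructed Bernoulli diffeomorphisms on every surface. Analytic examples are due to Gerber \cite{Ge} and to Lewowicz and Lima de S\'a \cite{LeL}, through perturbations that keep high order jets at the singular points. On the torus, Przytycki \cite{Pr} and Liverani \cite{Li} studied the birth of an island at the boundary of the set of Anosov maps.

We start, like Katok, from a hyperbolic automorphism of the torus divided by $-\mathrm{Id}$. Two of the four cone points are blown up and become the boundary of an annulus. A trigonometric identity shows that the automorphism never turns a certain explicit vector field backwards. At the two other cone points we slow down the dynamics so that it becomes smooth, with a singularity of codimension one. A power of the resulting map is a tilt map, and Theorem \ref{th:tilt} converts it into a twist map. In \cite{L2} the monotonicity of a lifted angle is deduced from the twist condition; here the implication is used in the other direction.

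Theorem \ref{th:tilt} is proved in Section 2. Section 3 contains an ergodicity criterion, Section 4 the construction of the tilt map, and Section 5 the proofs of Theorems \ref{th:codim} and \ref{th:analytic}.

We prove nothing about the standard family itself. Can a map of the form $(x,y)\mapsto(x+y+v(x),\,y+v(x))$, with $v$ smooth, have an ergodic region of instability? Can such a region occur $C^\infty$-close to an integrable map, or have irrational rotation numbers on its boundary?

\section{Radial fields and tilt maps}

In this section $M$ is a smooth compact annulus, oriented by a smooth area form $\omega$. All diffeomorphisms of $M$ are smooth and preserve $\omega$ and each boundary circle. We prove Theorem \ref{th:tilt} with $M$ in place of $\A$.

\subsection{Lifted angles}

Fix a radial field $V$ and a Riemannian metric. A pair $(z,\theta)\in M\times\R$ represents the direction at $z$ that makes the angle $\theta$ with $V(z)$. Let $\tau_g$ be a continuous determination of the angle from $V(g(z))$ to $Dg(z)V(z)$. The action of $Dg$ on directions has a unique lift
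$$\hat g(z,\theta)=(g(z),\hat g_z(\theta))\qquad\text{with}\qquad \hat g_z(0)=\tau_g(z).$$
Each $\hat g_z$ is an increasing homeomorphism of $\R$ that commutes with the translation by $\pi$. The position of an angle relative to $\pi\Z$ does not depend on the metric.

The pull-back of a function $\theta:M\to\R$ is defined by $\hat g_z(g^*\theta(z))=\theta(g(z))$. This operation preserves strict inequalities and commutes with the addition of $\pi$.

\subsection{Recognizing a twist map}

\begin{proposition}\label{pr:twist}
Let $f$ be a diffeomorphism of $M$ and $V$ a radial field such that $Df(z)V(z)$ is never parallel to $V(f(z))$. Then $f$ is smoothly conjugate to a positive twist map of $\A$, by a conjugacy that sends $\omega$ to a constant multiple of $dx\wedge dy$.
\end{proposition}

\begin{proof}
The hypothesis is open, so we may suppose that $V$ is smooth. Assume that $V$ has a closed orbit $\gamma$. It is essential because $V$ has no zero, and so it meets $f(\gamma)$ because $f$ preserves the area. Since $\omega(V\circ f,Df\,V)$ has a constant sign, all the intersections are transverse and have the same sign. This is impossible, since two loops of an annulus have algebraic intersection number zero.

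By the Poincar\'e--Bendixson Theorem, every orbit of $V$ therefore goes from one boundary circle to the other. So there are coordinates $(x,y)\in\A$ in which the orbits are vertical. Reparametrize $x$ by the area between two verticals, and then $y$ by the area density along each vertical. This makes $\omega$ a constant multiple of $dx\wedge dy$. By hypothesis $\partial_y(x\circ f)$ does not vanish. If it is negative, replace $x$ with $-x$.
\end{proof}

\subsection{Changing the generators}\label{ss:tower}

Suppose that $g$ tilts $V$. Let $\tilde M$ be the universal covering space of $M$, let $T$ generate the covering automorphisms, and let $\tilde g$ be a lift of $g$. Set $G=T^N\circ\tilde g^{-1}$. This map commutes with $T$.

\begin{lemma}\label{le:u}
Let $\delta>0$. If $N$ is large, then $M_N=\tilde M/G$ is a compact annulus and there is a smooth function $u:\tilde M\to\R$ such that
$$u\circ G=u+1,\qquad 0<u\circ T-u<\delta.$$
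\end{lemma}

\begin{proof}
Choose a smooth function $x$ on $\tilde M$ with $x\circ T=x+1$. For large $N$, the function $x\circ G-x$ takes its values in $[N/2,3N/2]$. So $G$ acts freely, properly and cocompactly, and the quotient is an annulus.

Let $\chi$ be a smooth function equal to $0$ on $(-\infty,-1]$, equal to $1$ on $[1,\infty)$, and strictly increasing in between. Set
$$u=\sum_{k<0}\chi\Big(\frac{x\circ G^k}{N}\Big)+\sum_{k\geq0}\Big(\chi\Big(\frac{x\circ G^k}{N}\Big)-1\Big).$$
The sums are locally finite and $u\circ G=u+1$. Moreover
$$u\circ T-u=\sum_{k\in\Z}\Big(\chi\Big(\frac{x\circ G^k+1}{N}\Big)-\chi\Big(\frac{x\circ G^k}{N}\Big)\Big).$$
Each term lies in $[0,\max\chi'/N]$. At each point, at least one and at most seven terms are non zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tilt}]
Set $\theta_0=0$ and $\theta_1=g^*\theta_0$. As $g$ tilts $V$, we have $\theta_1<0$ on $M$ and $\theta_1>-\pi$ on $\partial M$. Define $\theta_t$ for every real $t$ by
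$$\theta_t=t\,\theta_1\quad\text{if }t\in[0,1],\qquad \theta_{t+1}=g^*\theta_t.$$
This family is continuous and strictly decreasing in $t$.

On the boundary, the directions $\theta_0$ and $\theta_1$ point to the same side and differ by less than $\pi$. So all the directions $\theta_t$ are transverse to the boundary and point to that side. By uniform continuity, there is $\delta>0$ such that
\begin{equation}\label{eq:small}
0<t'-t<\delta\ \Longrightarrow\ 0<\theta_t-\theta_{t'}<\pi
\end{equation}
for $t\in[0,1]$. Applying the powers of $g^*$ extends this to every $t$.

Take $N$ and $u$ as in Lemma \ref{le:u}. At a point $\tilde z\in\tilde M$ above $z$, consider the direction $\theta_{u(\tilde z)}(z)$. This field of directions is invariant by $G$, because $G$ lifts $g^{-1}$ and $(g^{-1})^*\theta_{t+1}=\theta_t$. So it defines a radial field on $M_N$. Its pull-back by $T$ is given at $\tilde z$ by $\theta_{u(T\tilde z)}(z)$, which is not parallel to it by \eqref{eq:small}. Proposition \ref{pr:twist} applies to the map induced by $T$.
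\end{proof}

\begin{remark*}
Passing from $g$ to the map induced by $T$ amounts to changing the cross section of the suspension flow \cite{Fr}. Such quotients are familiar in renormalization; see for instance \cite{BCL}. What matters here is that the interpolation $\theta_t$ is only pointwise. The absence of closed leaves is recovered afterwards from the preservation of area.
\end{remark*}

\section{Increasing quadratic forms}

Let $F$ be a diffeomorphism and $U$ an invariant open set. A continuous field $Q$ of quadratic forms on $U$ is \emph{increasing} for $F$ if $F^*Q-Q$ is positive definite at every point of $U$. This section is devoted to the following criterion.

\begin{proposition}\label{pr:ergodic}
Let $O$ be a periodic orbit of $f\in\D^2$ and let $U=\mathrm{int}(\A)\setminus O$. Suppose that a power $F=f^m$, $m\geq1$, has an increasing form on $U$. Then $f$ is Bernoulli, its Lyapunov exponents are almost everywhere non zero, and every periodic point in $U$ is hyperbolic.
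\end{proposition}

We use the following facts about an area preserving $C^2$ surface diffeomorphism. The boundary plays no role, since one can extend the map to a closed surface and regard the area of $\A$ as an absolutely continuous invariant measure.

\begin{itemize}
\item[(W)] If the derivative sends a measurable field of closed sectors into its interior, then the Lyapunov exponents are almost everywhere non zero \cite{W2}.
\item[(P1)] If the exponents are almost everywhere non zero, then almost every point has a stable and an unstable manifold, which are $C^1$ immersed lines, and these laminations are absolutely continuous. In particular, a set of full area has full length in almost every unstable manifold. Also, if the stable manifolds of the points of a set of positive area all cross a $C^1$ arc transversally, then they meet it in a set of positive length \cite{Pe,BaP}.
\item[(P2)] If in addition every power of the map is ergodic, then the map is Bernoulli \cite{Pe,BaP}.
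\end{itemize}

\begin{proof}
Let $Q$ be increasing for $F$. We first show that $Q$ is indefinite at every point. If $Q_z\geq0$, then $Q_{F(z)}$ is positive definite. The open set where $Q$ is positive definite is forward invariant, and on this set the determinant of $Q$ relative to the area form increases strictly along orbits. By Poincar\'e recurrence the set is empty. The case $Q_z\leq0$ is excluded in the same way, using $F^{-1}$ and $-Q$.

So $\{Q\geq0\}$ is a field of sectors that $DF$ sends into its interior. This proves that the periodic points in $U$ are hyperbolic and, by (W), that the exponents are non zero.

Let $z\in U$ be a recurrent point to which (P1) applies. The backward orbit of any point of $W^u(z)$ accumulates on $z$, so $W^u(z)\subset U$. If $v\neq0$ is tangent to $W^u(z)$, then $Q(DF^{-n}v)$ decreases strictly with $n$, and tends to $0$ along the return times to $z$. So these numbers are all positive.

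Measure lengths on $W^u(z)$ with $\sqrt Q$, and let $l(z)\in(0,\infty]$ be the length of the shorter component of $W^u(z)\setminus\{z\}$. We have $l\circ F\geq l$, with strict inequality where $l$ is finite. Since $F$ preserves a finite measure, $l=\infty$ almost everywhere. The symmetric statements hold for stable manifolds.

Fix any $z_0\in U$, and choose local coordinates $(X,Y)$ in which $Q_{z_0}=dX^2-dY^2$. There are $c<1$ and a square centered at $z_0$ on which
$$Q(DF^{-1}v)\geq0\Rightarrow|dY(v)|\leq c\,|dX(v)|,\qquad Q(DFv)\leq0\Rightarrow|dX(v)|\leq c\,|dY(v)|.$$
In this square, typical unstable and stable manifolds are thus graphs of slope at most $c$ over the $X$-axis and the $Y$-axis respectively. They cannot end inside the square, since their halves have infinite length. So there is a neighborhood $U'$ of $z_0$ such that, for almost all $z$ and $z'$ in $U'$, the local unstable arc of $z$ crosses $W^s(z')$ transversally.

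Hopf's argument now applies. Let $\chi^+$ and $\chi^-$ be the forward and backward Birkhoff averages of a continuous function. For almost every $z\in U'$, we have $\chi^+=\chi^-=\chi^-(z)$ at almost every point of the unstable arc of $z$. As $\chi^+$ is constant on stable manifolds, (P1) gives $\chi^+=\chi^-(z)$ almost everywhere in $U'$. Since $U$ is connected and has full area, $F$ is ergodic.

The form $Q$ is increasing for every positive power of $F$. So every power of $f$ is ergodic, and (P2) concludes.
\end{proof}

\begin{remark*}
The use of increasing forms goes back to Lewowicz \cite{Le}. The argument above is the one of Burns and Gerber \cite{BuG} and of Katok \cite{Ka2}, in a situation where it simplifies because the form increases strictly at every point of $U$.
\end{remark*}

\section{A tilt map with a cusp}

\subsection{From a linear saddle to a cusp}

On the plane with coordinates $\zeta=(X,Y)$ and polar coordinates $(r,\varphi)$, set
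$$Z_0=X\partial_X-Y\partial_Y,\qquad Q=dX^2-dY^2.$$
On a second plane, with coordinates $(\xi,\eta)$, consider the \emph{cusp field}
$$\eta\,\partial_\xi+\xi^2\partial_\eta,$$
its local flow $\Phi^t$, and the dilations $\delta_\rho(\xi,\eta)=(\rho^2\xi,\rho^3\eta)$. Note that $\delta_\rho^{-1}\circ\Phi^t\circ\delta_\rho=\Phi^{\rho t}$.

\begin{proposition}\label{pr:cusp}
There exist a smooth bounded even function $\kappa:\R^2\setminus\{0\}\to(0,\infty)$, equal to $1$ for $r\geq1$, and a homeomorphism $\Xi:\R^2/\!\pm\,\to\R^2$ that fixes the origin and is a diffeomorphism elsewhere, such that:
\begin{enumerate}
\item the Lie derivative of $Q$ along $Z=\kappa Z_0$ is positive definite on $\R^2\setminus\{0\}$;
\item $\Xi(\rho^3\zeta)=\delta_\rho(\Xi(\zeta))$ for every $\rho>0$;
\item near the origin, $\Xi$ sends $Z$ to the cusp field and $\kappa^{-1}dX\wedge dY$ to $d\xi\wedge d\eta$.
\end{enumerate}
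\end{proposition}

\begin{proof}
Write $\kappa=e^\ell$ and $s=\log r$. We have
\begin{align*}
\mathcal L_ZQ&=2\kappa\,(dX^2+dY^2)+2\,d\kappa\,(X\,dX+Y\,dY)\\
&=2\kappa r^2\big((1+\partial_s\ell)\,ds^2+\partial_\varphi\ell\,ds\,d\varphi+d\varphi^2\big).
\end{align*}
So (1) is equivalent to
\begin{equation}\label{eq:cone}
(\partial_\varphi\ell)^2<4(1+\partial_s\ell).
\end{equation}
We first look for a homogeneous solution $\ell=s/3-\gamma(\varphi)$, with $\gamma$ smooth and $\pi$-periodic. In that case \eqref{eq:cone} reads $|\gamma'|<4/\sqrt3$.

\smallskip
\emph{The only invariant is the transit time.} The homogeneous field $Z$ on $(\R^2\setminus\{0\})/\pm$ has the first integral $H=XY$. The cusp field on $\R^2\setminus\{0\}$ has the first integral $H=\eta^2/2-\xi^3/3$. The following description holds for both.

Each non zero level of $H$ is one orbit, and the zero level consists of an incoming and an outgoing separatrix. A point outside the incoming separatrix goes to infinity in a finite time $t_+$. The function $t_+$ is smooth: far along the orbit it is given by
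$$\int_X^\infty\frac{dv}{v\,\kappa(v,H/v)}\qquad\text{or by}\qquad\int_\xi^\infty\frac{dv}{\sqrt{2H+2v^3/3}},$$
and one can differentiate under the integral sign. The backward escape time $t_-$ is likewise smooth outside the outgoing separatrix. On the level $H\neq0$, the sum $t_++t_-$ is a constant $\Theta(H)$. Setting $\Theta(0)=\infty$, each of the pairs $(H,t_+)$ and $(H,t_-)$ is a diffeomorphism from its domain onto $\{(H,t):0<t<\Theta(H)\}$. The area form under consideration is $dH\wedge dt_+$, since its contraction with the field is $dH$.

Suppose that $\Theta$ is the same function for the two fields. Then matching the coordinates $(H,t_+)$, and matching the coordinates $(H,t_-)$, give the same map where both are defined. We get a diffeomorphism $\Xi$ between the punctured planes that conjugates the fields and the area forms. The dilations $\zeta\mapsto\rho^3\zeta$ and $\delta_\rho$ both multiply $H$ by $\rho^6$ and $t_\pm$ by $\rho^{-1}$. So (2) holds, and $\Xi$ extends to a homeomorphism at the origin.

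\smallskip
\emph{Matching the transit times.} In both cases $\Theta(H)=c_\pm|H|^{-1/6}$, where $\pm$ is the sign of $H$. For the cusp, Euler's reflection formula gives
$$\frac{c_+}{c_-}=\frac{\int_{-1}^\infty(v^3+1)^{-1/2}dv}{\int_1^\infty(v^3-1)^{-1/2}dv}=\frac{B(\frac13,\frac12)+B(\frac13,\frac16)}{B(\frac16,\frac12)}=\frac1{\sqrt3}+\frac2{\sqrt3}=\sqrt3.$$
For $Z$, the relations $\dot\varphi=-\kappa\sin2\varphi$ and $r^2\sin2\varphi=2H$ give
$$c_\pm=2^{-1/6}\int_0^{\pi/2}e^{\gamma(\pm\varphi)}(\sin2\varphi)^{-5/6}d\varphi.$$
Let $\lambda=9/5$. Let $\gamma_0$ be the $\pi$-periodic triangular function that equals $4\lambda\varphi/\pi$ on $[-\pi/4,\pi/4]$ and is symmetric about $\pi/4$. Its slope $4\lambda/\pi$ is less than $4/\sqrt3$. For $\gamma=\gamma_0$ we find
$$\frac{c_+}{c_-}=\frac{\int_0^1e^{\lambda t}(\sin\frac{\pi t}2)^{-5/6}dt}{\int_0^1e^{-\lambda t}(\sin\frac{\pi t}2)^{-5/6}dt}\geq\frac{\int_0^1e^{\lambda t}t^{-5/6}dt}{\int_0^1e^{-\lambda t}t^{-5/6}dt}=\frac{S_0+S_1}{S_0-S_1}.$$
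The inequality is Chebyshev's, applied to the increasing functions $e^{2\lambda t}$ and $(t/\sin\frac{\pi t}2)^{5/6}$ and to the measure $e^{-\lambda t}t^{-5/6}dt$. The numbers $S_0$ and $S_1$ are the even and odd parts of the series $\sum_j\lambda^j/(j!\,(6j+1))$:
$$S_0=1+\frac{\lambda^2}{26}+\frac{\lambda^4}{600}+\frac{\lambda^6}{26640}+\dots<1.15,\qquad S_1>\frac\lambda7+\frac{\lambda^3}{114}+\frac{\lambda^5}{3720}>0.31.$$
So $c_+/c_->146/84>\sqrt3$.

Smoothing $\gamma_0$ by convolution keeps this inequality and the bound on the slope. The ratio equals $1$ for $\gamma=0$, so multiplying by a suitable factor in $(0,1)$ makes it equal to $\sqrt3$. After adding a constant, we get a function $\gamma$ with $|\gamma'|<4/\sqrt3$ for which the two functions $\Theta$ coincide.

\smallskip
\emph{Cutting off.} Take $\ell=\sigma(s)-\chi(s)\gamma(\varphi)$. Here $\sigma$ is smooth and non decreasing, equal to $s/3$ for $s\leq-1$ and to $0$ for $s\geq0$. The smooth function $\chi$ takes its values in $[0,1]$, and equals $1$ near $-\infty$ and $0$ for $s\geq-1$. If $|\chi'|$ is small enough, then \eqref{eq:cone} holds everywhere.
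\end{proof}

\subsection{The annulus and the map}

On the torus $(\R/2\pi\Z)^2$, consider the automorphism
$$A(a,b)=(b,\,4b-a),$$
whose eigenvalues are $\mu=2+\sqrt3$ and $\mu^{-1}$. Let $(X,Y)$ be linear coordinates with $dX\wedge dY=da\wedge db$, in which $A$ is the time $\log\mu$ map of $Z_0$. The constant form $Q=dX^2-dY^2$ is increasing for $A$.

The quotient of the torus by $-\mathrm{Id}$ is a sphere with four cone points. The map $A$ fixes $(0,0)$ and $(\pi,\pi)$, and exchanges $z_1=(\pi,0)$ and $z_2=(0,\pi)$. Near each of these four points we write $\zeta=(\alpha,\beta)$ for the translated coordinates $(a,b)$, in which $A$ is linear.

We blow up the two fixed cone points, using as coordinates the polar angle of $\zeta$ modulo $\pi$ and $I=|\zeta|^2/2\geq0$. In these coordinates the area form and the map $A$ extend smoothly to $I=0$. On each of the two boundary circles, $A$ acts projectively, with two hyperbolic fixed points.

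Let $\varepsilon>0$ be small. Near $z_1$ and $z_2$ we make three changes:
\begin{itemize}
\item we use $\Xi(\zeta/\varepsilon)$ as a chart, called a \emph{cusp chart};
\item we divide the area form by $\kappa(\zeta/\varepsilon)$;
\item we replace the linear map by the time $\log\mu$ map of $\kappa(\zeta/\varepsilon)Z_0$, still going from the chart at $z_i$ to the chart at $z_{3-i}$.
\end{itemize}
By Proposition \ref{pr:cusp}, we obtain a smooth compact annulus $M$, a smooth area form $\omega$, and a smooth diffeomorphism $\psi$ preserving $\omega$. The map $\psi$ equals $A$ outside a neighborhood of $\{z_1,z_2\}$ of size $O(\varepsilon)$. Close to these two points it equals $\Phi^{\log\mu}$ in the cusp charts. The form $Q$ is increasing for $\psi$ on $\mathrm{int}(M)\setminus\{z_1,z_2\}$.

\subsection{The tilt property}

\begin{proposition}\label{pr:tiltexample}
There exist an odd integer $L$ and $\varepsilon>0$ such that $g=\psi^L$ tilts a radial field of $M$.
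\end{proposition}

\begin{proof}
\emph{The radial field.} The vector field
$$W(a,b)=(\sin a,\sin b)$$
is odd. So it descends to the quotient, where it vanishes only at the cone points. Near the blown up points we have $W=\pm\zeta+O(|\zeta|^3)$, with one sign at each of them. Hence $W/I$ extends continuously to the boundary, entering along one circle and leaving along the other. We take for $V$ a positive multiple of $W$, equal to $W/I$ near the boundary, and we now modify it near $z_1$ and $z_2$.

Fix a union $B$ of two small disks centered at these points, independent of $\varepsilon$. In $B\setminus\{z_1,z_2\}$ we measure \emph{flat angles} from $\partial_a$, with the metric $da^2+db^2$. Let $\phi$ be the flat angle of $\zeta$. Say that a line field has \emph{defect} $\Delta$ if its flat angle is $-\phi+\Delta$ modulo $\pi$, where $\Delta$ is a continuous real function on $B\setminus\{z_1,z_2\}$.

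The field $W=\pm(\sin\alpha,-\sin\beta)$ has a defect that is bounded by $\pi/2$ and vanishes on both coordinate axes. The field $\partial_\xi$ of the cusp chart has a defect too. Indeed, along a small positive loop around $z_i$ it turns by $-2\pi$ relative to the tangent of the loop, whose flat angle increases by $\pi$. By Proposition \ref{pr:cusp}(2), this second defect depends only on $\phi$, and not on $\varepsilon$.

Interpolating between the two defects in the region $r<\varepsilon$ gives a line field that is continuous on $B$, including at $z_1$ and $z_2$. We orient it like $W$. This defines a radial field $V$, whose defect satisfies $|\Delta|\leq C$ with $C$ independent of $\varepsilon$.

\smallskip
\emph{Away from the cusps.} Call a point \emph{ordinary} if it lies outside two disks of radius $O(\varepsilon)$ around $z_1$ and $z_2$, chosen large enough that the modifications of $A$ and $W$ affect neither the point nor its image. The key identity is
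\begin{equation}\label{eq:key}
\begin{aligned}
\det\big(W(Az),AW(z)\big)&=\sin b\,\big(4\sin b-\sin a-\sin(4b-a)\big)\\
&=4\sin^2b\,\big(1-\cos b\,\cos(a-2b)\big).
\end{aligned}
\end{equation}
This quantity is non negative. It vanishes only if $\sin b=0$, and then the two vectors are both equal to $(0,-\sin a)$.

On the boundary, the vectors $V\circ\psi$ and $D\psi\,V$ point to the same side. Their determinant is obtained by dividing \eqref{eq:key} by $I\cdot(I\circ A)$ and passing to the limit. In the direction $(\alpha,\beta)$ it is a positive multiple of $\beta^2(\beta^2+(\alpha-2\beta)^2)$.

So at ordinary points the angle from $V\circ\psi$ to $D\psi\,V$ has a continuous determination $\tau_\psi$ with values in $[0,\pi)$. It vanishes only where $\sin b=0$, or on the boundary where $\beta=0$. Therefore it cannot vanish at two consecutive ordinary points of an orbit. The determination $\tau_\psi$ extends continuously to the two remaining disks, and this defines the lift $\hat\psi$.

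\smallskip
\emph{Near the cusps.} Fix a smaller union of disks $B'$, independent of $\varepsilon$, such that $\psi(B')\subset B$. A tangent vector at $\zeta\neq0$ with flat angle $\theta$ makes with $V$ the angle $\theta+\phi-\Delta(\zeta)$ modulo $\pi$. Follow $\zeta$, $\phi$ and $\theta$ continuously along the local flow and its derivative during the time $\log\mu$, to obtain $\zeta'$, $\phi'$ and $\theta'$. On each punctured disk of $B'$, there is then an integer $k$ such that $\hat\psi$ acts by
$$\theta+\phi-\Delta(\zeta)\ \longmapsto\ \theta'+\phi'-\Delta(\zeta')+k\pi.$$
To compute $k$, take an ordinary point on the axis $\beta=0$, with $\theta=\phi=0$. Since $A(1,0)=(0,-1)$, and since directions cannot cross the eigenlines of $A$, we get $\theta'=\phi'=-\pi/2$. Both defects vanish, and so does $\tau_\psi$. Hence $k=1$.

Consider an orbit that stays in $B'\setminus\{z_1,z_2\}$ for $n$ steps. The angle $\phi$ changes by less than $\pi$ in total, because the point does not cross the eigenlines. The angle $\theta$ changes by less than $2\pi$, because the derivative of the flow sends each component of $\{Q>0\}$ into itself. It follows that
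$$\hat\psi^n_z(0)\geq n\pi-3\pi-2C$$
in the flat metric. Choose an odd integer $L\geq3$ for which the right-hand side is at least $\pi$. The inequality $\hat\psi^L_z(0)\geq\pi$ does not depend on the metric, and it extends to $z_1$ and $z_2$ by continuity.

\smallskip
\emph{Conclusion.} Since $\kappa$ is bounded, we can choose $\varepsilon$ so small that every orbit segment $z,\dots,\psi^L(z)$ containing a non ordinary point lies in $B'$. For such a segment, $\hat\psi^L_z(0)\geq\pi$.

For any other segment, $\tau_\psi$ is non negative at each step and positive at one of the first two. As the maps $\hat\psi_z$ are increasing, $\hat\psi^L_z(0)>0$.

Finally, on the boundary, $\hat\psi$ preserves the interval of lifted directions that contains $0$ and consists of directions transverse to the boundary. So $\hat\psi^L_z(0)<\pi$ there.
\end{proof}

\begin{remark*}
The quotient by $-\mathrm{Id}$ and the slowing down come from \cite{Ka1}, where the time change is radial and the singular points are flat. The angular factor $e^{-\gamma}$ is what lowers the codimension to one. Closed orbits that are hyperbolic on one side only also appear at the edge of the focusing caps of Donnay \cite{Do}.
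\end{remark*}

\section{Bernoulli twist maps}

\subsection{The map $f_0$}

Apply the construction of Section \ref{ss:tower} to the map $g$ of Proposition \ref{pr:tiltexample}. Identify $M_N$ with $\A$ so that $T$ induces a positive twist map $f_0\in\D^\infty$.

As $L$ is odd, $g$ exchanges $z_1$ and $z_2$. The preimage of $\{z_1,z_2\}$ in $\tilde M$ is therefore a single orbit of the group generated by $T$ and $G$. It is discrete, so it projects to a single periodic orbit $O$ of $f_0$. Let $m$ be its period, and set $F_0=f_0^m$ and $U_0=\mathrm{int}(\A)\setminus O$.

Each point of $O$ inherits a cusp chart. If $\tilde z\in\tilde M$ lies above it, then $T^m\tilde z=G^j\tilde z$, where $j=u(T^m\tilde z)-u(\tilde z)>0$. The map $G^{-j}\circ T^m$ fixes $\tilde z$, lifts $g^j$ and induces $F_0$. So in the cusp chart
$$F_0=\Phi^{t_0},\qquad t_0=jL\log\mu>0.$$

We transport $Q$ to $\A$ in the same way as the radial field. Define
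$$Q_t=(1-t)\,Q+t\,g^*Q\quad\text{if }t\in[0,1],\qquad Q_{t+1}=g^*Q_t.$$
The form equal to $Q_{u(\tilde z)}$ at the point $\tilde z$ is invariant by $G$. It defines a continuous form $\Q$ on $U_0$, and
\begin{equation}\label{eq:increment}
F_0^*\Q-\Q=Q_{u\circ T^m}-Q_u=\int_u^{u\circ T^m}\partial_tQ_t\,dt.
\end{equation}
For $t\in(i,i+1)$, the form $\partial_tQ_t=(g^i)^*(g^*Q-Q)$ is positive definite. The function $u\circ T^m-u$ is positive and $G$-invariant, so it is bounded below by a positive constant. In particular $\Q$ is increasing for $F_0$. This property is stable in the following sense.

\begin{lemma}\label{le:robust}
Let $F$ be a $C^2$ diffeomorphism of $\A$ with the same value and the same derivative as $F_0$ at every point of $O$. If $F$ is close enough to $F_0$ in the $C^2$ topology, then $\Q$ is increasing for $F$ on $U_0$.
\end{lemma}

\begin{proof}
On a compact subset of $U_0$ the condition is open in the $C^1$ topology. It remains to treat fixed neighborhoods of the boundary and of $O$.

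\smallskip
\emph{Near the boundary.} We consider $C_0$; the other circle is similar. Call a form \emph{tame} if it is the product of $y$ and of a quadratic form in $(dx,dy/y)$ whose coefficients are continuous up to $y=0$.

Let $F=(x',y')$ be a $C^2$ diffeomorphism that preserves the boundary. Then $y'=yw$, where $w$ is a positive $C^1$ function that depends continuously on $F$, and
$$dx'=\partial_xx'\,dx+y\,\partial_yx'\,\frac{dy}y,\qquad\frac{dy'}{y'}=\frac{\partial_xw}w\,dx+\Big(1+\frac{y\,\partial_yw}w\Big)\frac{dy}y.$$
So the pull-back of a tame form by $F$ is tame, and its coefficients depend continuously on $F$ in the uniform norm. The same formulas show that tameness does not depend on the coordinates.

Near $\partial M$, the flat metric is $2I\,(d\phi^2+(dI/2I)^2)$. Hence the constant forms are tame, and the coefficient matrix of a positive definite constant form is positive definite up to the boundary. So $\Q$ is tame, and by \eqref{eq:increment} the coefficient matrix of $F_0^*\Q-\Q$ is positive definite up to the boundary. This remains true for $F$ close to $F_0$.

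\smallskip
\emph{Near a point of $O$.} Work in the cusp chart. Let $S=\{\xi^6+\eta^4=1\}$, and let $K$ be a compact neighborhood of $S$ that does not contain the origin. For small $\rho>0$, set on $K$
$$\Q_\rho=\rho^{-6}\delta_\rho^*\Q,\qquad F_\rho=\delta_\rho^{-1}\circ F\circ\delta_\rho,\qquad F_{0,\rho}=\Phi^{\rho t_0}.$$
The sets $\delta_\rho(S)$ fill a punctured neighborhood of the origin. So we must show that $F_\rho^*\Q_\rho-\Q_\rho$ is positive definite on $S$ for all small $\rho$.

In this chart $\delta_\rho^*Q=\rho^6Q$, and the powers of $g$ are given by the flow $\Phi$. So $\Q_\rho$ is a combination of a bounded number of forms $(\Phi^{\rho t})^*Q$, with $t$ bounded and with coefficients that are Lipschitz functions of $u\circ\delta_\rho$. The forms $\Q_\rho$ are therefore uniformly Lipschitz on $K$.

Similarly, each rescaled form $\partial_tQ_t$ is the integral of $(\Phi^{t'})^*\mathcal L_ZQ$ over an interval of small times $t'$ of length $\rho L\log\mu$. Here $Z$ is the cusp field, and $\mathcal L_ZQ$ is positive definite on $K$ by Proposition \ref{pr:cusp}(1) and homogeneity. By \eqref{eq:increment}, there is $c>0$ such that, for all small $\rho$,
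\begin{equation}\label{eq:margin}
F_{0,\rho}^*\Q_\rho-\Q_\rho\geq c\,\rho\,(d\xi^2+d\eta^2)\quad\text{on }S.
\end{equation}

Let $d$ be the $C^2$ norm of $F-F_0$ in the chart. This difference vanishes at the origin together with its derivative, and $\|\delta_\rho\|=\rho^2$. So $(F-F_0)\circ\delta_\rho$ has $C^1$ norm $O(d\rho^4)$ on $K$. As $\|\delta_\rho^{-1}\|=\rho^{-3}$, the difference $F_\rho-F_{0,\rho}$ has $C^1$ norm $O(d\rho)$. Therefore $F_\rho^*\Q_\rho-F_{0,\rho}^*\Q_\rho=O(d\rho)$ on $S$. For small $d$, this error is less than the margin in \eqref{eq:margin}, uniformly in $\rho$.
\end{proof}

\subsection{The hypersurface}

\begin{proof}[Proof of Theorem \ref{th:codim}]
Fix $z_0\in O$ and its cusp chart. For $f\in\D^2$ close to $f_0$, write $F=f^m=(F^1,F^2)$ in this chart. The derivative of $F_0$ at the origin is the Jordan block $J=\left(\begin{smallmatrix}1&t_0\\0&1\end{smallmatrix}\right)$. So, on a fixed small interval $|\xi|\leq\xi_0$, the equation $F^1(\xi,\eta)=\xi$ defines a $C^2$ function $\eta_f(\xi)$ that depends continuously on $f$. Set
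$$\sigma_f(\xi)=F^2(\xi,\eta_f(\xi))-\eta_f(\xi),\qquad\nu(f)=\min_{|\xi|\leq\xi_0}\sigma_f(\xi).$$
The zeros of $\sigma_f$ correspond to the fixed points of $F$ near $z_0$. At such a point,
\begin{equation}\label{eq:trace}
2-\operatorname{tr}DF=\det(DF-\mathrm{Id})=-\partial_\eta F^1\cdot\sigma_f'.
\end{equation}
The equations of the cusp field give $\eta_{f_0}=O(\xi^2)$ and $\sigma_{f_0}=t_0\xi^2+O(\xi^3)$. If $\xi_0$ and $\mathcal U$ are small, then $\sigma_f$ is strictly convex and positive at $\pm\xi_0$ for every $f\in\mathcal U$. The function $\nu$ is continuous, and $\nu(f_0)=0$.

Let $(h_s)$ be a smooth Hamiltonian flow, supported in a small disk around $z_0$ that contains no other point of $O$, whose vector field equals $\partial_\eta$ near $z_0$. For $f$ close to $f_0$ and $s$ small, we have $(h_s\circ f)^m=F+(0,s)$ on a fixed neighborhood of $z_0$. We take $\xi_0$ small enough for this neighborhood to contain the graphs of the functions $\eta_f$. Then $\sigma_{h_s\circ f}=\sigma_f+s$, which proves (1).

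If $\nu(f)<0$, then $\sigma_f$ has a zero where $\sigma_f'<0$. By \eqref{eq:trace}, the trace at the corresponding fixed point is less than $2$. It is also close to $2$, so the point is elliptic. This proves (3).

Suppose that $\nu(f)=0$. Then $f$ has a periodic orbit $O_f$ close to $O$, along which $DF$ has determinant $1$ and trace $2$. At each point of $O_f$, the matrix $DF$ is thus unipotent and close to $J$. It is conjugate to $J$ by a matrix close to the identity, namely the one with columns $t_0^{-1}(DF-\mathrm{Id})e_2$ and $e_2$.

Consequently there is a smooth diffeomorphism $h$ of $\A$ that sends $O$ to $O_f$, such that $h^{-1}\circ F\circ h$ has the same derivative as $F_0$ on $O$. We can take it affine in the cusp charts near $O$, and as $C^2$-close to the identity as we like by shrinking $\mathcal U$. By Lemma \ref{le:robust}, the form $h_*\Q$ is increasing for $F$ on $\mathrm{int}(\A)\setminus O_f$. Proposition \ref{pr:ergodic} shows that $f$ is Bernoulli with non zero exponents, and that $O_f$ is its only non hyperbolic periodic orbit in the interior.

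Finally, the periodic points of $f_0$ on the boundary come from those of $g$, and their return maps are positive powers of $g$. So the restrictions of $f_0$ to $C_0$ and $C_1$ have periodic points, all of them hyperbolic. This property is open in the $C^1$ topology. By preservation of area, the periodic points of $f$ on the boundary are then hyperbolic in $\A$. This proves (2).
\end{proof}

\subsection{Analytic examples}

\begin{proof}[Proof of Theorem \ref{th:analytic}]
Choose $s_0>0$ such that the path $(h_s\circ f_0)_{|s|\leq s_0}$ lies in $\mathcal U$ and satisfies $\nu(h_s\circ f_0)=s$. The group $\D^\infty$ is connected by smooth paths, by Moser's lemma. So $h_s\circ f_0$ is the time one map of a time dependent Hamiltonian that is smooth in all variables, including $s$, and constant on each boundary circle. Such a Hamiltonian can be written
$$c(s,t)\,y+y(1-y)\,k(s,t,x,y),$$
with $c$ and $k$ smooth.

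Approximate $c$ and $k$ in the $C^3$ topology by polynomials in $s$, $t$, $y$, $\cos2\pi x$ and $\sin2\pi x$. The new time one maps form a continuous path of real-analytic elements of $\D^2$. If the approximation is good enough, this path lies in $\mathcal U$ and $\nu$ has opposite signs at its two ends. By the Intermediate Value Theorem, $\nu$ vanishes at one of its points, and Theorem \ref{th:codim}(2) applies to this map.
\end{proof}

\end{document}
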